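\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\tp}{\tilde p}
\newcommand{\tu}{\tilde u}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}

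\begin{document}

\title{Adaptive nonparametric estimation of optimal transport maps:
the Pinsker constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study estimation of the optimal transport map between two unknown
distributions on the torus of dimension $d\ge3$, from samples of sizes $n$ and
$m$. For maps in a Sobolev ball we find the exact asymptotics of the minimax
quadratic risk, both locally and globally. The constant is an explicit
functional of the source density and of the map, and the sample sizes enter only
through $nm/(n+m)$. It is attained by a procedure which uses neither the
smoothness index nor the radius of the ball.%
\footnote{{\sl AMS Subject Classification}: primary 62G05; secondary 62G20,
62C20, 49Q22.}%
\footnote{{\sl Key words}: adaptive estimation, asymptotic efficiency, Brenier
map, oracle inequality, Pinsker's constant, van Trees inequality.}
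\end{abstract}

\section{Introduction}\label{I}

Let $\T^d=\R^d/\Z^d$ with $d\ge3$. We observe two samples
\begin{equation}\label{I.1}
X_1,\dots,X_n\qquad\text{and}\qquad Y_j=T(X'_j),\quad 1\le j\le m,
\qquad T(x)=x+\nabla u(x).
\end{equation}
Here the $X_i$ and $X'_j$ are i.i.d.\ on $\T^d$ with an unknown density $p$, the
$X'_j$ are not observed, and $u$ is an unknown periodic function such that
$|x|^2/2+u(x)$ is convex. Thus $T$ is the optimal transport map, for the
quadratic cost, from the law of $X_1$ to the law of $Y_1$ (Brenier, 1991;
Cordero-Erausquin, 1999). The problem is to estimate $T$ in $L_2(p)$.

Optimality in this problem has so far meant optimality of the rate. H\"utter and
Rigollet (2021) showed that for maps of smoothness $s>1$ and $n=m$ the minimax
risk is of order $n^{-2s/(2s+d-2)}$, up to logarithmic factors. Manole,
Balakrishnan, Niles-Weed and Wasserman (2024) and Balakrishnan and Manole (2025)
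reached this rate by plug-in estimators when both densities are smooth. Divol,
Niles-Weed and Pooladian (2025) treated general function classes. Rates for
unbalanced transport and for arbitrary valid maps are in Ponnoprat, Isobe and
Imaizumi (2026) and Balakrishnan (2026). Exact constants are known for related
questions. These include efficient estimation of the transport cost (Manole et
al., 2024), the pointwise limit law of a particular estimator of $T$ on the torus
(Manole et al., 2023), and the cost of planar random matching (Ambrosio, Stra and
Trevisan, 2019; Armegioiu, Goldman, Grotto and Trevisan, 2026). For the map itself
we know of no result giving the minimax constant in dimension $d\ge3$, or even
showing that the normalized minimax risk converges.

Optimal maps are used, for example, as multivariate quantile functions
(Chernozhukov, Galichon, Hallin and Henry, 2017). In that case $p$ is a fixed
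reference density, which corresponds to $n=\infty$. When two populations are
compared, $p$ is a nuisance parameter, and one wants to know what it costs not to
know it.

We prove for model \eqref{I.1} the analogue of the theorem of Pinsker (1980). Put
$\nu=nm/(n+m)$. We show that the minimax risk over a Sobolev class, multiplied by
$\nu^{2s/(2s+d-2)}$, converges to an explicit constant, and that a single
procedure attains this constant for all values of the smoothness and the radius.
The result holds for every $s>1$ and with no relation between $n$ and $m$. The
density $p$ is only assumed to be H\"older continuous, with an arbitrarily small
exponent, and bounded away from zero.

The main idea comes from Galtchouk and Pergamenshchikov (2008), who treat
regression with a noise level depending on the unknown function. They cut the
domain into cells on which this level is almost constant, put a Gaussian prior on
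a smoothly truncated trigonometric basis in each cell, and apply a van Trees
inequality (Gill and Levit, 1995). They match the resulting bound by selecting
among Pinsker weights. Model \eqref{I.1} is heteroscedastic in the same sense. At
the point $x$ and frequency $\omega$ the noise level turns out to be
\begin{equation}\label{I.2}
\frac{|\omega|^2}{\nu\,p(x)\,\big(\omega\cdot(\nabla T(x))^{-1}\omega\big)^2}\,,
\end{equation}
which depends on the unknown map.

Two further problems have to be solved. For the lower bound, each perturbation of
the map must be divided between the source and the target in the least favourable
way. For the upper bound, there are no direct observations of $T$ to which
weights could be applied. We create them by Newton steps for the Monge--Amp\`ere
equation. The linearization behind these steps is classical (see Loeper and
Rapetti, 2005, and, in statistics, Manole et al., 2023). We also use the semi-dual
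estimator of H\"utter and Rigollet (2021) as a starting point, hold-out selection
(Wegkamp, 2003; Rigollet and Tsybakov, 2007), and spatially varying Pinsker
weights (Golubev and Nussbaum, 1990). The local form of the risk bounds follows
Golubev (1991).

Section~\ref{Ad} describes the procedure, Section~\ref{Co} the conditions and
Section~\ref{M} the results. The upper bound is proved in Section~\ref{U}.
Section~\ref{Tr} gives a lower bound for parametric submodels,
Section~\ref{Fa} constructs the submodel we need, and Section~\ref{L} completes
the lower bound. Technical proofs are in the Appendix.

\section{Adaptive procedure}\label{Ad}

Integrals without a domain are over $\T^d$. We write $\|F\|^2=\int|F|^2$, and
$\|F\|_p^2=\int|F|^2p$ for a density $p$. The uniform norm is $\|\cdot\|_\infty$,
the H\"older seminorm is $[\,\cdot\,]_\eta$, and $[a]$ is the integer part of a
number $a$. The symbol $\w$ denotes the Kantorovich distance, that is, the supremum
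of the differences of integrals of $1$-Lipschitz functions. Potentials are taken
modulo constants, and we put
$$
T_v=\id+\nabla v,\qquad A_v=I+\nabla^2v .
$$
Fix $0<\eta<1$ and $K>1$ and define
\begin{equation}\label{Ad.1}
\begin{aligned}
\cP&=\Big\{p:\ \textstyle\int p=1,\ K^{-1}\le p\le K,\ [p]_\eta\le K\Big\},\\
\cU&=\big\{v\in C^2(\T^d):\ K^{-1}I\le A_v\le KI,\ [\nabla^2v]_\eta\le K\big\}.
\end{aligned}
\end{equation}
These sets are convex, and compact in $C$ and $C^2$ respectively. For $v\in\cU$ the
map $T_v$ is a diffeomorphism of $\T^d$, and $T_v$, $T_v^{-1}$ are $K$-Lipschitz.

Let $\nu=nm/(n+m)$ be large and put $L=[\ln\nu]$. A \emph{block} consists of $n'$
of the $X_i$ and $m'$ of the $Y_j$. Its \emph{size} is $\nu'=n'm'/(n'+m')$, and its
empirical measures are denoted by $P'$ and $Q'$. We set aside $2L$ disjoint small
blocks with $n'=[n/L^2]$ and $m'=[m/L^2]$. The remaining observations form the main
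block. A small block has size at least $\nu/(2L^2)$, and the main block has size at
least $(1-2/L)\nu$.

From the first small block we compute the pilot estimators
\begin{equation}\label{Ad.2}
\tp\in\operatorname*{argmin}_{f\in\cP}\w(f,P'),\qquad
\hat u_0\in\operatorname*{argmin}_{v\in\cU}\Big(\int v\,dP'+\int v^\star dQ'\Big),
\end{equation}
where $v^\star(y)=-\min_{x\in\R^d}(v(x)+|x-y|^2/2)$. All minimizers are chosen
measurably. We put
$$
\cC=\{v\in\cU:\ \|\nabla(v-\hat u_0)\|\le\nu^{-1/(5d)}\}.
$$

The estimator is then updated $L$ times. Step $k$ uses a training block and a
validation block, neither of which has been used before. The training block at step
$L$ is the main block, and all the other blocks are small. We denote by $\nu_k$ the
size of the $k$th training block.

At step $k$ put $\tu=\hat u_{k-1}$ and $B=\tp A_{\tu}^{-1}$. For a square
integrable vector field $F$, let $g_F\in H^1(\T^d)$ be the solution with zero mean
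of
\begin{equation}\label{Ad.3}
\int B\nabla g_F\cdot\nabla h=\int F\cdot\nabla h\qquad\text{for all }h\in H^1(\T^d).
\end{equation}
We have $\|\nabla g_F\|\le K^2\|F\|$. If $F$ is bounded, then $g_F$ is continuous
(Gilbarg and Trudinger, 2001, Theorem 8.24). For such $F$ the training block gives
the statistic
\begin{equation}\label{Ad.4}
\cY(F)=\int F\cdot\nabla\tu+\int g_F\circ T_{\tu}^{-1}\,dQ'-\int g_F\,dP',
\end{equation}
and the validation block gives $\cY'(F)$ by the same formula. These are nearly
unbiased estimators of $\int F\cdot\nabla u$. Let
$e_\omega(x)=\exp(\ii\,\omega\cdot x)$ for $\omega\in2\pi\Z^d$. We estimate the
Fourier coefficient of $\nabla u$ by the vector $\hat\vartheta_\omega$ with
coordinates $\cY(e_{-\omega}\mathbf e_i)$, $1\le i\le d$, where $(\mathbf e_i)$ is
the standard basis and $\cY$ is extended by complex linearity.

Fix $\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{l\in\Z^d}\chi^2(x-l)=1$. For
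$l\in\{1,\dots,L\}^d$ let $\chi_l$ be the periodic extension of $\chi(Lx-l)$, so
that $\sum_l\chi_l^2=1$. The weights are indexed by the set
$$
\cA=\big\{(\beta,\Omega)=(1+i/L,\ (1+1/L)^j):\ 0\le i,j\le L^2\big\}.
$$
For $\alpha=(\beta,\Omega)\in\cA$ we put
$$
w_\beta(z)=\min\{1,(1+1/L-z^\beta)_+\},\quad
\Omega_l=\Omega\,\tp(l/L)^{1/(2\beta)},\quad
\lambda_l(\omega)=w_\beta(|\omega|/\Omega_l),
$$
and define the real vector field
\begin{equation}\label{Ad.5}
\hat V_\alpha=\sum_l\chi_l^2\sum_\omega\lambda_l(\omega)\,\hat\vartheta_\omega e_\omega .
\end{equation}
Step $k$ ends with the choice
\begin{equation}\label{Ad.6}
\hat\alpha\in\operatorname*{argmin}_{\alpha\in\cA}
\big(\|\hat V_\alpha\|_{\tp}^2-2\cY'(\tp\,\hat V_\alpha)\big),\qquad
\hat u_k=\operatorname*{argmin}_{v\in\cC}\|\nabla v-\hat V_{\hat\alpha}\|_{\tp}\,.
\end{equation}
The final estimator is
\begin{equation}\label{Ad.7}
\hat T_*=\id+\nabla\hat u_L .
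\end{equation}
Since $\hat u_L\in\cU$, it is itself an optimal transport map.

\section{Conditions}\label{Co}

For a vector field $F$ with Fourier coefficients $F_\omega$ put
$|F|_s^2=\sum_\omega|\omega|^{2s}|F_\omega|^2$. We impose the following conditions
in model \eqref{I.1}.
\begin{itemize}
\item[$\mathbf H_1)$] \emph{The density $p$ belongs to $\cP$ and the potential $u$
belongs to $\cU$.}
\item[$\mathbf H_2)$] \emph{For some unknown $s>1+\eta$ and $r>0$ we have
$|\nabla u|_s^2\le r$.}
\end{itemize}
Every $s>1$ is allowed if $\eta$ is small enough. Let $\Theta$ be the set of pairs
$(p,u)$ satisfying both conditions. By the Arzel\`a--Ascoli theorem and Fatou's
lemma, $\Theta$ is compact for the distance
$\|p-p'\|_\infty+\|\nabla^2(u-u')\|_\infty$. We write $\Theta_\delta(p_0,u_0)$ for
the open ball in $\Theta$ with centre $(p_0,u_0)$ and radius $\delta$.

Put $D=d-2$. The noise level \eqref{I.2} enters the risk through the continuous
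functional
\begin{equation}\label{Co.1}
\varsigma(p,u)=\int p(x)^{D/(2s)}\,\Phi(A_u(x))\,dx,\qquad
\Phi(A)=\frac1{(2\pi)^d}\int_{S^{d-1}}\frac{de}{(e\cdot A^{-1}e)^2}\,,
\end{equation}
where $de$ is the surface measure.

For example, suppose that $s>1+\eta+d/2$. Then $\mathbf H_2)$ bounds
$\|\nabla^2u\|_\infty+[\nabla^2u]_\eta$ by the Sobolev embedding. For large $K$ the
requirement $u\in\cU$ therefore reduces to the strong convexity
$A_u\ge K^{-1}I$. For the identity map $\Phi(I)=|S^{d-1}|/(2\pi)^d$, and for $d=4$
we have $\Phi(A)=\sqrt{\det A}/(8\pi^2)$ for every $A$.

\section{Main results}\label{M}

An estimator is any map $\hat T=\id+\hat V$, where $\hat V$ is a periodic vector
field depending measurably on the observations. Its risk is
$$
\cR(\hat T;p,u)=\E_{p,u}\|\hat V-\nabla u\|_p^2 .
$$
All limits are taken as $\nu\to\infty$, which is the same as $\min(n,m)\to\infty$.
Inequalities are asserted for large $\nu$, and $c,C$ denote positive constants
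which may change from line to line. Let $\E_k$ be the conditional expectation given
the blocks used before step $k$.

We start with an oracle inequality for one step of the procedure.

\begin{theorem}\label{Th.1}
Assume $\mathbf H_1)$. There is an event $\Xi$, determined by the pilot block and
of probability at least $1-e^{-\sqrt\nu}$, on which
$\|\tp-p\|_\infty\le\nu^{-c}$ and, for $1\le k\le L$,
\begin{multline*}
\big(\E_k\|\nabla(\hat u_k-u)\|_{\tp}^2\big)^{1/2}
\le\min_{\alpha\in\cA}\big(\E_k\|\hat V_\alpha-\nabla u\|_{\tp}^2\big)^{1/2}\\
+CL^3\nu^{-1/2}+\nu^{-c}\|\nabla(\hat u_{k-1}-u)\|_{\tp}\,.
\end{multline*}
The constants, and the threshold for $\nu$, depend only on $d$, $\eta$ and $K$.
\end{theorem}

The proof is in Appendix~\ref{A.3}. To state the asymptotic results, put
$\mu=2s/(2s+D)$ and
\begin{equation}\label{M.1}
\gamma(p,u)=\Gamma_s\,\big(r-|\nabla u|_s^2\big)^{1-\mu}\,\varsigma(p,u)^{\mu},
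\qquad
\Gamma_s=\frac{(2s+D)^{1-\mu}}{D}\Big(\frac s{s+D}\Big)^{\mu}.
\end{equation}

\begin{theorem}\label{Th.2}
For all $s>1+\eta$, $r>0$ and $(p_0,u_0)\in\Theta$, the estimator \eqref{Ad.7}
satisfies
$$
\lim_{\delta\to0}\ \limsup_{\nu\to\infty}\ \nu^\mu
\sup_{\Theta_\delta(p_0,u_0)}\cR(\hat T_*;p,u)\le\gamma(p_0,u_0).
$$
\end{theorem}

No estimator does better, even if it knows $s$, $r$ and the centre $(p_0,u_0)$.

\begin{theorem}\label{Th.3}
For all $s>1+\eta$, $r>0$, $(p_0,u_0)\in\Theta$ and $\delta>0$,
$$
\liminf_{\nu\to\infty}\ \nu^\mu\,\inf_{\hat T}\
\sup_{\Theta_\delta(p_0,u_0)}\cR(\hat T;p,u)\ge\gamma(p_0,u_0).
$$
\end{theorem}

\begin{cor}\label{Cor}
For all $s>1+\eta$ and $r>0$,
$$
\lim_{\nu\to\infty}\nu^\mu\inf_{\hat T}\sup_\Theta\cR(\hat T;p,u)
=\lim_{\nu\to\infty}\nu^\mu\sup_\Theta\cR(\hat T_*;p,u)
=\max_\Theta\gamma(p,u).
$$
\end{cor}

\begin{remark}
If $p=p_0\in\cP$ is known and infinitely differentiable, the same results hold with
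$\nu=m$. In the procedure one replaces $P'$ and $\tp$ by $p_0$. In
Sections~\ref{Fa} and~\ref{L} one takes $\kappa=0$ and regularizes only $u_0$. The
proofs are otherwise unchanged. So for $n=m$, not knowing the source multiplies the
local minimax risk by exactly $2^{2s/(2s+d-2)}$.
\end{remark}

\begin{remark}
The procedure uses $\eta$ and $K$, although formula \eqref{M.1} does not involve
them. We do not treat domains with a boundary or dimensions $d\le2$, and we make no
claim about computational cost.
\end{remark}

\section{Upper bound}\label{U}

We first bound the risk of one member of the family \eqref{Ad.5}, and then apply
Theorem~\ref{Th.1}. For $a,b>0$ let
\begin{equation}\label{U.1}
\Omega_*(a,b)=\Big(\frac{\nu\,a\,(s+D)(2s+D)}{s\,b}\Big)^{1/(2s+D)},\qquad
c_s=\int_0^1(1-z^s)^2z^{D-1}dz .
\end{equation}
Since $c_s=2s^2/(D(s+D)(2s+D))$, substitution shows that for $\Omega=\Omega_*(a,b)$
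\begin{equation}\label{U.2}
a\,\Omega^{-2s}+\frac{c_s\,b\,\Omega^D}{\nu}
=\frac{s\,b\,\Omega^D}{D(s+D)\,\nu}
=\Gamma_s\,a^{1-\mu}\,b^\mu\,\nu^{-\mu}.
\end{equation}

Fix $\bar r>r-|\nabla u_0|_s^2$ and $\bar\varsigma>\varsigma(p_0,u_0)$. Choose
$\omega_0$ so large that the frequencies $|\omega|\le\omega_0$ contribute more than
$r-\bar r$ to $|\nabla u_0|_s^2$. This finite sum is continuous in $u$. Hence, for
small $\delta$, every $(p,u)\in\Theta_\delta(p_0,u_0)$ satisfies
\begin{equation}\label{U.3}
\sum_{|\omega|>\omega_0}|\omega|^{2s}|(\nabla u)_\omega|^2\le\bar r,\qquad
\varsigma(p,u)\le\bar\varsigma .
\end{equation}
Take $\tilde\alpha=(\beta,\Omega)\in\cA$ with $s\le\beta\le s+1/L$ and
$1\le\Omega/\Omega_*(\bar r,\bar\varsigma)\le1+1/L$. Then $\Omega$ grows as a power
of $\nu$, while $L$ grows logarithmically.

\begin{theorem}\label{Th.U}
On $\Xi$, uniformly in $k$ and in the pairs $(p,u)$ satisfying $\mathbf H_1)$ and
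\eqref{U.3},
\begin{multline*}
\big(\E_k\|\hat V_{\tilde\alpha}-\nabla u\|_{\tp}^2\big)^{1/2}
\le(1+o(1))\Big(\bar r\,\Omega^{-2s}+\frac{c_s\bar\varsigma\,\Omega^D}{\nu_k}\Big)^{1/2}\\
+\nu^{-c}\|\nabla(\hat u_{k-1}-u)\|_{\tp}\,.
\end{multline*}
\end{theorem}

\begin{proof}
Write $M_bF=\sum_\omega b(\omega)F_\omega e_\omega$ and
$\Lambda F=\sum_l\chi_l^2M_{\lambda_l}F$. By convexity
\begin{equation}\label{U.4}
|\Lambda F|^2\le\sum_l\chi_l^2\,|M_{\lambda_l}F|^2,
\end{equation}
so that $\|\Lambda F\|\le L^{d/2}\|F\|$. The weights vanish for
$|\omega|>2\max_l\Omega_l$. Let $\xi$ be the trigonometric polynomial with
coefficients $\hat\vartheta_\omega-\E_k\hat\vartheta_\omega$ for
$|\omega|\le2\max_l\Omega_l$. By Lemma~\ref{Le.lin},
$$
\hat V_{\tilde\alpha}-\nabla u=(\Lambda\nabla u-\nabla u)+\Lambda\xi+\Lambda R,
\qquad \|R\|\le\nu^{-c}\|\nabla(\hat u_{k-1}-u)\|.
$$
The term $\Lambda R$ gives the last term in the theorem, with a smaller $c$. The
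term $\Lambda\xi$ is centred, and in Appendix~\ref{A.4} we show that
\begin{equation}\label{U.5}
\nu_k\,\E_k\|\Lambda\xi\|_{\tp}^2\le\Omega^D\big(c_s\,\varsigma(p,u)+o(1)\big).
\end{equation}

It remains to bound the bias. Put $b_l(\omega)=(1-w_\beta(z))/z^s$ with
$z=|\omega|/\Omega_l$. We have $1-w_\beta(z)\le\min(1,z^\beta)\le z^s$, and
$w_\beta(z)=1$ for $z\le1/L$. Hence $0\le b_l\le1$, $\Lip(b_l)\le CL^s/\Omega$, and
$b_l$ vanishes for $|\omega|\le\omega_0$. Therefore
$$
\nabla u-M_{\lambda_l}\nabla u=\Omega_l^{-s}M_{b_l}G,\qquad
G=\sum_{|\omega|>\omega_0}|\omega|^s(\nabla u)_\omega e_\omega,\qquad\|G\|^2\le\bar r .
$$
Since $\tp\in\cP$ and $\beta\to s$, we have
$\tp\,\Omega_l^{-2s}=(1+o(1))\Omega^{-2s}$ on the support of $\chi_l$. Convexity and
Lemma~\ref{Le.mult} now give
$$
\|\Lambda\nabla u-\nabla u\|_{\tp}^2
\le(1+o(1))\,\Omega^{-2s}\sum_l\|\chi_lM_{b_l}G\|^2
\le(1+o(1))\,\bar r\,\Omega^{-2s}.
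$$
Together with \eqref{U.3} and \eqref{U.5} this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th.2}]
On $\Xi$ put $\rho_k=(\E_1\|\nabla(\hat u_k-u)\|_{\tp}^2)^{1/2}$.
Theorems~\ref{Th.1} and~\ref{Th.U} and Minkowski's inequality give
$$
\rho_k\le(1+o(1))\big(\bar r\,\Omega^{-2s}+c_s\bar\varsigma\,\Omega^D/\nu_k\big)^{1/2}
+CL^3\nu^{-1/2}+2\nu^{-c}\rho_{k-1}.
$$
The middle term is $o(\nu^{-\mu/2})$, because $\mu<1$. For $k<L$ the first term is at
most $CL\nu^{-\mu/2}$. Since $\rho_0\le C$, iteration yields
$$
\rho_{L-1}\le CL\nu^{-\mu/2}+C(2\nu^{-c})^{L-1}\le CL\nu^{-\mu/2}.
$$
At the last step $\nu_L/\nu\to1$. So by \eqref{U.2}
$$
\nu^\mu\rho_L^2\le(1+o(1))\,\Gamma_s\,\bar r^{1-\mu}\,\bar\varsigma^{\,\mu}.
$$
On $\Xi$ the ratio $p/\tp$ tends to one uniformly. The loss of $\hat T_*$ is bounded,
so the complement of $\Xi$ contributes $O(e^{-\sqrt\nu})$ to the risk. It remains to
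let $\bar r\downarrow r-|\nabla u_0|_s^2$ and
$\bar\varsigma\downarrow\varsigma(p_0,u_0)$.
\end{proof}

\section{Lower bound for parametric transport models}\label{Tr}

For a function $f$ and a diffeomorphism $T$ we write
$T_\#f=(f/\det\nabla T)\circ T^{-1}$. Consider a family
$(p_\theta,u_\theta)\in\cP\times\cU$, where $\theta$ runs over an open subset $\cO$
of a Euclidean space. Assume that the family is infinitely differentiable in
$(x,\theta)$. Put
$$
T_\theta=T_{u_\theta},\qquad B_\theta=p_\theta A_{u_\theta}^{-1},\qquad
q_\theta=(T_\theta)_\#p_\theta,\qquad\partial_j=\partial/\partial\theta_j .
$$
Thus $q_\theta$ is the density of $Y_1$. Let $\pi$ be a Lipschitz probability
density with compact support in $\cO$, such that
$\cI_j=\int(\partial_j\pi)^2/\pi\,d\theta<\infty$. Let $\tilde\E$ denote the
expectation in model \eqref{I.1} with $\theta$ drawn from $\pi$.

\begin{theorem}\label{Th.Tr}
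Put $\dot q_j=(T_\theta^{-1})_\#\partial_jq_\theta$. Then
\begin{equation}\label{Tr.1}
\dot q_j=\partial_jp_\theta-\dv(B_\theta\nabla\partial_ju_\theta).
\end{equation}
For any affine function $a(\theta)$ and any estimator $\hat a$,
\begin{equation}\label{Tr.2}
\tilde\E(\hat a-a)^2\ge\frac{(\partial_ja)^2}{\tilde\E F_j+\cI_j}\,,\qquad
F_j(\theta)=\int\frac{n(\partial_jp_\theta)^2+m\,\dot q_j^{\,2}}{p_\theta}\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $h$ be smooth. Differentiate the identity
$\int hq_\theta=\int h(T_\theta)p_\theta$ and use
$\nabla(h\circ T_\theta)=A_{u_\theta}\nabla h(T_\theta)$. This gives
$$
\int h(T_\theta)\,\dot q_j=\int h(T_\theta)\,\partial_jp_\theta
+\int\nabla(h\circ T_\theta)\cdot B_\theta\nabla\partial_ju_\theta ,
$$
and \eqref{Tr.1} follows by integration by parts. A change of variables gives
$\int(\partial_jq_\theta)^2/q_\theta=\int\dot q_j^{\,2}/p_\theta$. Hence $F_j$ is the
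Fisher information of the two samples about $\theta_j$.

The rest is the van Trees argument. We may assume that the left side of
\eqref{Tr.2} is finite. Let $f_\theta$ be the joint density of the observations and
put $\varrho_j=\partial_j\ln(f_\theta\pi)$. Integration by parts in $\theta_j$ gives
$\tilde\E(\hat a-a)\varrho_j=\partial_ja$. Since $\partial_j\ln f_\theta$ is centred
given $\theta$, we have $\tilde\E\varrho_j^2=\tilde\E F_j+\cI_j$. The
Cauchy--Schwarz inequality gives \eqref{Tr.2}.
\end{proof}

\section{Parametric family of localized potentials}\label{Fa}

In this section $(p_0,u_0)\in\Theta$ is infinitely differentiable and satisfies all
the inequalities in \eqref{Ad.1} and $\mathbf H_2)$ strictly. Put
$$
r_0=r-|\nabla u_0|_s^2,\qquad B_0=p_0A_{u_0}^{-1},\qquad
\cD\psi=\dv(B_0\nabla\psi).
$$
Fix an integer $J$ and a number $0<\tau<1/2$. Constants and remainders may depend
on $J$ and $\tau$, except for $C_0$, which depends only on $(p_0,u_0)$.

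Divide $\T^d$ into cubes $Q_l$ of side $1/J$ with centres $x_l$, and put
$p_l=p_0(x_l)$ and $A_l=A_{u_0}(x_l)$. Choose $I_l\in C_c^\infty(\operatorname{int}Q_l)$
with $0\le I_l\le1$ and $J^d\int I_l\ge1-\tau$. The functions
$$
\phi_\omega(x)=J^{d/2}(\cos\omega\cdot x+\sin\omega\cdot x),\qquad\omega\in2\pi J\Z^d,
$$
are orthonormal on each cube, and $\nabla\phi_\omega=\omega\phi_{-\omega}$. For a
number $\Omega$ to be chosen, put $\Omega_l=\Omega p_l^{1/(2s)}$. The index $j$ runs
over the pairs $(l,\omega)$ with $\omega\in2\pi J\Z^d$ and
$\tau\Omega_l\le|\omega|\le(1-\tau)\Omega_l$. There are $O(\Omega^d)$ such pairs. We
set
\begin{equation}\label{Fa.1}
\psi_j=\frac{I_l\,\phi_\omega}{|\omega|},\qquad
\Psi_\theta=\sum_j\theta_j\psi_j,\qquad u_\theta=u_0+\Psi_\theta,\qquad
\sigma_j^2=\frac{|\omega|^2}{\nu\,p_l\,(\omega\cdot A_l^{-1}\omega)^2}\,.
\end{equation}

We now divide the perturbation between the two samples. Let $\kappa=m/(n+m)$ and
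\begin{equation}\label{Fa.2}
p_\theta=\begin{cases}
p_0+\kappa\,\cD\Psi_\theta&\text{if }m\le n,\\[1mm]
(T_\theta^{-1}\circ T_{u_0})_\#\big(p_0-(1-\kappa)\cD\Psi_\theta\big)&\text{if }m>n.
\end{cases}
\end{equation}
In both cases $\int p_\theta=1$, and the density of the larger sample is affine in
$\theta$. Fix $0<\epsilon<s-1-\eta$ and define
$$
N(\theta)=\max_{0\le i\le3}\Omega^{1+s-i-\epsilon}\|\nabla^i\Psi_\theta\|_\infty,
\qquad\cO=\{\theta:N(\theta)<3\}.
$$
The $\psi_j$ are linearly independent, so $N$ is a norm. We assume that $\Omega$ and
the prior variances $t_j$ satisfy the following conditions.
\begin{itemize}
\item[$\mathbf A_1)$] \emph{$\Omega\asymp\nu^{1/(2s+D)}$, and
$t_j\asymp\Omega^{-2s-d}$ uniformly in $j$.}
\item[$\mathbf A_2)$] \emph{$\limsup_{\nu\to\infty}\sum_jt_j|\omega|^{2s}<r_0$.}
\end{itemize}

\begin{prop}\label{Pr.1}
Assume $\mathbf A_1)$. For large $\nu$ and all $\theta\in\cO$ we have
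$(p_\theta,u_\theta)\in\cP\times\cU$. Uniformly in $\theta\in\cO$ and $j$,
$$
\|p_\theta-p_0\|_\infty+\|\nabla^2\Psi_\theta\|_\infty\to0,\qquad
F_j(\theta)\le(1+C_0/J+o(1))\,\sigma_j^{-2}.
$$
\end{prop}

\begin{proof}
On $\cO$ we have $\|\nabla\Psi_\theta\|_\infty=o(1/\Omega)$,
$\|\nabla^2\Psi_\theta\|_\infty=o(1)$ and $\|\nabla^3\Psi_\theta\|_\infty=o(\Omega)$.
By interpolation, $[\nabla^2\Psi_\theta]_\eta\le C\Omega^{1-s+\epsilon+\eta}\to0$.
Hence $\cD\Psi_\theta\to0$ in $C^\eta$, and $S=T_{u_0}^{-1}\circ T_\theta$ tends to
the identity in $C^{1,\eta}$. In the second case of \eqref{Fa.2},
$$
p_\theta=\big((p_0-(1-\kappa)\cD\Psi_\theta)\circ S\big)\det\nabla S .
$$
So in both cases $p_\theta\to p_0$ in $C^\eta$ and
$\|\nabla p_\theta\|_\infty=o(\Omega)$. This proves the first two assertions. It also
shows that $B_\theta-B_0=o(1)$ and $\nabla B_\theta=o(\Omega)$ uniformly.

We have $\nabla\psi_j=O(1)$ and
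$\nabla^2\psi_j=-|\omega|^{-1}\omega\omega^{\top}I_l\phi_\omega+O(1)$. Therefore,
uniformly on $\T^d$,
\begin{equation}\label{Fa.3}
\dv(B_\theta\nabla\psi_j)=\cD\psi_j+o(\Omega),\qquad
\cD\psi_j=-\frac{\omega\cdot B_0\omega}{|\omega|}\,I_l\phi_\omega+O(1).
\end{equation}
If $m\le n$, then \eqref{Tr.1} gives
$$
\partial_jp_\theta=\kappa\,\cD\psi_j,\qquad
\dot q_j=-(1-\kappa)\cD\psi_j+o(\Omega).
$$
If $m>n$, then $\dot q_j=-(1-\kappa)((\cD\psi_j)\circ S)\det\nabla S$. Here
$\|S-\id\|_\infty=o(1/\Omega)$ and $\|\nabla\cD\psi_j\|_\infty=O(\Omega^2)$. Using
\eqref{Tr.1} again, we get
$$
\dot q_j=-(1-\kappa)\big(\cD\psi_j+o(\Omega)\big),\qquad
\partial_jp_\theta=\kappa\,\cD\psi_j+o(\Omega).
$$
In each case the remainder which carries no factor $\kappa$ or $1-\kappa$ belongs to
the smaller sample, and $\min(n,m)\le2\nu$. Since $n\kappa^2+m(1-\kappa)^2=\nu$, we
obtain
$$
F_j(\theta)=\nu\int\frac{(\cD\psi_j)^2}{p_0}+o(\nu\Omega^2)
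=\nu\int p_0\,\frac{(\omega\cdot A_{u_0}^{-1}\omega)^2}{|\omega|^2}\,I_l^2\phi_\omega^2
+o(\nu\Omega^2).
$$
Now replace $p_0$ and $A_{u_0}$ by their values at $x_l$, and use
$\|I_l\phi_\omega\|\le1$ and $\sigma_j^{-2}\asymp\nu\Omega^2$.
\end{proof}

\begin{prop}\label{Pr.2}
Assume $\mathbf A_1)$ and $\mathbf A_2)$. For large $\nu$ there is a Lipschitz density
$\pi$ with compact support in $\{\theta\in\cO:|\nabla u_\theta|_s^2\le r\}$ such that
$\cI_j\le(1+o(1))/t_j$ uniformly in $j$.
\end{prop}

\begin{proof}
Let $\varphi$ be the joint density of independent variables
$\theta_j\sim\mathcal N(0,t_j)$. We first work under $\varphi$, and call an event
negligible if its probability is $O(\nu^{-a})$ for every $a$.

At a fixed point, a derivative of $\Psi_\theta$ of order $i\le3$ is a centred Gaussian
variable with variance at most $C\Omega^{2(i-1-s)}$. Outside a negligible event
$\max_j|\theta_j|\le1$, and then these derivatives are $C\Omega^{d+3}$-Lipschitz in
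$x$. A union bound over a grid of polynomial size shows that $\{N>1\}$ is negligible.

For a fixed smooth function $f$, Parseval's identity and the inequality
$$
\big||\omega+\omega'|^{s+1}-|\omega|^{s+1}\big|\le C|\omega|^s(1+|\omega'|)^{s+1}
$$
show that
$M_{|\cdot|^{s+1}}(fe_\omega)=|\omega|^{s+1}fe_\omega+O(|\omega|^s)$ in $L_2$. It
follows that $|\nabla\psi_j|_s\le(1+o(1))|\omega|^s$. By independence and
$\mathbf A_2)$,
$$
\limsup_{\nu\to\infty}\E|\nabla u_\theta|_s^2
=|\nabla u_0|_s^2+\limsup_{\nu\to\infty}\sum_jt_j|\nabla\psi_j|_s^2<r_1^2
$$
for some $r_1<\sqrt r$. Multiplication by $I_l$ is bounded on $H^{s+1}$, so
$|\nabla\Psi_\theta|_s\le C\Omega^s|\theta|$. Thus $|\nabla u_\theta|_s$ is a
$C\Omega^{-d/2}$-Lipschitz function of the standard Gaussian vector
$(\theta_j/\sqrt{t_j})$. By Gaussian concentration, the event
$\{|\nabla u_\theta|_s>r_1\}$ is negligible.

Take Lipschitz functions $h_1,h_2$ with values in $[0,1]$, equal to one on $[0,1]$ and
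$[0,r_1]$ respectively, and vanishing on $[2,\infty)$ and $[\sqrt r,\infty)$. Put
$$
h(\theta)=h_1(N(\theta))\,h_2(|\nabla u_\theta|_s),\qquad\pi=h^2\varphi/\E h^2 .
$$
The function $h$ is $\nu^C$-Lipschitz and equals one outside a negligible event. Also
$\partial_jh=0$ almost everywhere on $\{h=1\}$. Consequently
$$
\cI_j\le\frac{\E(2\partial_jh-h\,\theta_j/t_j)^2}{\E h^2}\le\frac{1+o(1)}{t_j}\,.
$$
\end{proof}

\section{Lower bound}\label{L}

\begin{proof}[Proof of Theorem~\ref{Th.3}]
We first reduce the problem to the setting of Section~\ref{Fa}. Let $\varrho_t$ be a
smooth nonnegative mollifier at scale $t$. The pairs
$$
\big((1-t)\,p_0*\varrho_t+t,\ (1-t)\,u_0*\varrho_t\big)
$$
are smooth. They satisfy all the constraints strictly, because the constraints are
convex and translation invariant and the pair $(1,0)$ satisfies them strictly. They
converge to $(p_0,u_0)$ as $t\to0$, and their Sobolev seminorms do not exceed that of
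$u_0$. So the lower limit of $\gamma$ along these pairs is at least $\gamma(p_0,u_0)$.
It therefore suffices to prove the theorem for a centre as in Section~\ref{Fa}.

Put $\varsigma_J=J^{-d}\sum_lp_l^{D/(2s)}\Phi(A_l)$ and choose
\begin{equation}\label{L.1}
\Omega=\Omega_*\big((1-\tau)r_0,\varsigma_J\big),\qquad
t_j=\sigma_j^2\big(\Omega_l^s/|\omega|^s-1\big).
\end{equation}
Then $t_j\asymp\nu^{-1}\Omega^{-2}\asymp\Omega^{-2s-d}$, so $\mathbf A_1)$ holds. We have
$p_l^{-1}\Omega_l^{2s+D}=\Omega^{2s+D}p_l^{D/(2s)}$, and Lemma~\ref{Le.sum} gives
$$
\sum_jt_j|\omega|^{2s}
=(1+o(1))\,\frac{\Omega^{2s+D}\varsigma_J}{\nu}\int_\tau^{1-\tau}z^{s+D-1}(1-z^s)\,dz
\le(1+o(1))(1-\tau)r_0 .
$$
In the last step we used that the integral over $[0,1]$ equals $s/((s+D)(2s+D))$.
Hence $\mathbf A_2)$ holds. By Propositions~\ref{Pr.1} and~\ref{Pr.2}, the prior $\pi$
is concentrated on pairs in $\Theta_\delta(p_0,u_0)$ when $\nu$ is large. The maximal
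risk over this set is thus at least the Bayes risk.

The vector fields $E_j=\mathbf 1_{Q_l}\,\phi_{-\omega}\,\omega/|\omega|$ are
orthonormal. For an estimator $\hat T=\id+\hat V$ put
$$
\hat a_j=\int E_j\cdot\hat V,\qquad a_j(\theta)=\int E_j\cdot\nabla u_\theta .
$$
Bessel's inequality on each cube gives
$$
\|\hat V-\nabla u_\theta\|_{p_\theta}^2
\ge(1-C_0/J-o(1))\sum_jp_l\,(\hat a_j-a_j(\theta))^2 .
$$
The functions $a_j$ are affine, and by the Riemann--Lebesgue lemma
$$
\partial_ja_j=\int I_l\,\phi_{-\omega}^2+O(1/\Omega)\ge1-\tau-o(1).
$$
Apply Theorem~\ref{Th.Tr} to each $a_j$, with the bounds on $F_j$ and $\cI_j$ from
Section~\ref{Fa}. For large $J$ the Bayes risk of every estimator is at least
$$
(1-o(1))\,(1-\tau)^2\,\frac{1-C_0/J}{1+C_0/J}\,\sum_j\frac{p_l}{\sigma_j^{-2}+t_j^{-1}}\,.
$$
By \eqref{L.1} and Lemma~\ref{Le.sum}, the last sum equals
$$
\sum_jp_l\,\sigma_j^2\Big(1-\frac{|\omega|^s}{\Omega_l^s}\Big)
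=(1+o(1))\,\frac{\Omega^D\varsigma_J}{\nu}\int_\tau^{1-\tau}z^{D-1}(1-z^s)\,dz .
$$
Multiply by $\nu^\mu$ and let $\nu\to\infty$. Then let $J\to\infty$ and $\tau\to0$.
The sums $\varsigma_J$ tend to $\varsigma(p_0,u_0)$, and the integral tends to
$s/(D(s+D))$. By the second equality in \eqref{U.2}, the limit is $\gamma(p_0,u_0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
The function $\gamma$ is upper semicontinuous on the compact set $\Theta$, so it
attains its maximum. Theorem~\ref{Th.3} at a maximizer gives the lower bound. Given
$\epsilon>0$, Theorem~\ref{Th.2} provides a ball around each point of $\Theta$ on which
the upper limit of the normalized maximal risk of $\hat T_*$ is at most
$\max_\Theta\gamma+\epsilon$. Finitely many of these balls cover $\Theta$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Properties of trigonometric multipliers}\label{A.1}

\begin{lemma}\label{Le.mult}
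Let $b$ and $b_l$ be Lipschitz functions on $\R^d$ with $|b_l|\le1$. Then
\begin{align}
\|M_b(fe_\omega)-b(\omega)fe_\omega\|&\le\Lip(b)\,\|\nabla f\|,\label{A.m1}\\
\Big(\sum_l\|\chi_lM_{b_l}G\|^2\Big)^{1/2}
&\le\Big(1+CL^{1+d/2}\max_l\Lip(b_l)\Big)\|G\|.\label{A.m2}
\end{align}
\end{lemma}

\begin{proof}
Parseval's identity gives \eqref{A.m1}. It also gives
$$
\|M_b(e_\omega G)-e_\omega M_bG\|\le\Lip(b)\,|\omega|\,\|G\|.
$$
The Fourier coefficients of $\chi_l$ satisfy
$\sum_\omega|\omega|\,|(\chi_l)_\omega|\le CL$. Hence
$$
\|\chi_lM_{b_l}G\|\le\|M_{b_l}(\chi_lG)\|+CL\Lip(b_l)\|G\|
\le\|\chi_lG\|+CL\Lip(b_l)\|G\|.
$$
There are $L^d$ indices $l$, and $\sum_l\|\chi_lG\|^2=\|G\|^2$. This proves
\eqref{A.m2}.
\end{proof}

\begin{lemma}\label{Le.sum}
Let $w$ be a bounded, piecewise continuous function on $[0,\infty)$ with compact
support, and let $J$ be fixed. As $\Omega\to\infty$, uniformly in
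$K^{-1}I\le A\le KI$,
$$
\sum_{\omega\in2\pi J\Z^d\setminus\{0\}}
\frac{w(|\omega|/\Omega)\,|\omega|^2}{(\omega\cdot A^{-1}\omega)^2}
=\frac{\Omega^D}{J^d}\Big(\Phi(A)\int_0^\infty w(z)z^{D-1}dz+o(1)\Big).
$$
\end{lemma}

\begin{proof}
Since $d\ge3$, the terms with $|\omega|\le t\Omega$ contribute $O(t^D\Omega^D)$. The
remaining terms form a Riemann sum, whose limit is computed in polar coordinates.
Finally let $t\to0$.
\end{proof}

\subsection{Pilot estimators and linearization}\label{A.2}

Let $q=(T_u)_\#p$. With the empirical measures of the pilot block, define
$$
\Xi=\{\w(P',p)+\w(Q',q)\le\nu^{-1/(2d)}\}.
$$
For $d\ge3$, the expected Kantorovich distance between a law on the unit cube and its
empirical measure based on $n'$ points is at most $Cn'^{-1/d}$ (Fournier and Guillin,
2015, Theorem 1). Changing one point changes this distance by at most $C/n'$. By the
bounded differences inequality,
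$\mathbf P(\Xi^c)\le2\exp(-c\nu^{1-1/d}/L^2)\le e^{-\sqrt\nu}$.

\begin{lemma}\label{Le.pilot}
Assume $\mathbf H_1)$. On $\Xi$ we have $u\in\cC$ and
$$
\|\tp-p\|_\infty+\sup_{v\in\cC}\|\nabla^2(v-u)\|_\infty\le\nu^{-c}.
$$
\end{lemma}

\begin{proof}
We use the standard stability argument for the semi-dual. Let $v\in\cU$ and
$y=T_u(x)$. The function $z\mapsto v(z)+|z-y|^2/2$ has Hessian at most $KI$, minimum
$-v^\star(y)$, and gradient $\nabla(v-u)(x)$ at $z=x$. Therefore
$$
v(x)+\tfrac12|\nabla u(x)|^2+v^\star(y)\ge\frac{|\nabla(v-u)(x)|^2}{2K}\,.
$$
The left side vanishes for $v=u$. Subtracting and integrating, we get
$$
\frac{\|\nabla(v-u)\|_p^2}{2K}\le\int(v-u)\,p+\int(v^\star-u^\star)\,q .
$$
For $v=\hat u_0$, the right side with $P',Q'$ in place of $p,q$ is nonpositive. The
functions $v$ and $v^\star$ are Lipschitz uniformly over $\cU$. So on $\Xi$ we have
$\|\nabla(\hat u_0-u)\|^2\le C\nu^{-1/(2d)}$, and hence $u\in\cC$. It follows that
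$\|\nabla(v-u)\|\le2\nu^{-1/(5d)}$ for all $v\in\cC$. By \eqref{Ad.2} we also have
$\w(\tp,p)\le2\nu^{-1/(2d)}$.

Let $f$ be either $\tp-p$ or a second derivative of $v-u$. Then $[f]_\eta\le C$, and
$$
\|f\|_\infty\le Ct^\eta+\|f*\varrho_t\|_\infty\le Ct^\eta+Ct^{-d-1}\nu^{-1/(5d)}.
$$
Take $t$ to be a small negative power of $\nu$.
\end{proof}

\begin{lemma}\label{Le.lin}
Assume $\mathbf H_1)$. On $\Xi$, at each step $k$, there is a vector field $R$
determined by the earlier blocks such that
$\|R\|\le\nu^{-c}\|\nabla(\hat u_{k-1}-u)\|$ and, for every bounded $F$,
$$
\E_k\cY(F)=\int F\cdot(\nabla u+R),\qquad
\operatorname{Var}_k\cY(F)\le\frac1{\nu_k}\int g_F^2\,(p+\nu^{-c}).
$$
The same holds for $\cY'$, with the same $R$ and with the size of the validation block
in place of $\nu_k$.
\end{lemma}

\begin{proof}
Put $\tu=\hat u_{k-1}$, $v=u-\tu$ and $\Delta=\|\nabla^2v\|_\infty$. Then
$\Delta\le\nu^{-c}$ by Lemma~\ref{Le.pilot}, and $\|\nabla v\|_\infty\le C\Delta$ by
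periodicity. For $0\le t\le1$ we have $\tu+tv\in\cU$. Define
$$
S_t=T_{\tu}^{-1}\circ T_{\tu+tv},\qquad p_t=(S_t)_\#p .
$$
Thus $S_0=\id$, and $p_1$ is the density of $T_{\tu}^{-1}(Y_1)$. We have
$$
\partial_tS_t(x)=A_{\tu}^{-1}(S_tx)\,\nabla v(x),\qquad
p_t(S_tx)=p(x)\,\frac{\det A_{\tu}(S_tx)}{\det A_{\tu+tv}(x)}\,.
$$
Hence $|S_tx-x|\le K|\nabla v(x)|$, and the H\"older conditions give
$\|p_t-p\|_\infty\le C\Delta^\eta$. Since $1/n'+1/m'=1/\nu'$, this proves the bound on
the variance.

For smooth $g$, differentiation of $\int g(S_t)\,p$ in $t$ and a change of variables
give
$$
\int g\,(p_1-p)=\int\nabla g\cdot(B\nabla v+E),\qquad
E=A_{\tu}^{-1}\int_0^1\big(p_t\,(\nabla v)\circ S_t^{-1}-\tp\,\nabla v\big)\,dt .
$$
The identity extends to $g\in H^1$ by density. We have
$$
|\nabla v(S_tx)-\nabla v(x)|\le K\Delta\,|\nabla v(x)|,
$$
and the Jacobian of $S_t$ is bounded above and below. Therefore
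$$
\|E\|\le C\big(\Delta^\eta+\|\tp-p\|_\infty\big)\|\nabla v\|.
$$
Take $g=g_F$. By \eqref{Ad.3},
$$
\int\nabla g_F\cdot B\nabla v=\int F\cdot\nabla v,\qquad
\int\nabla g_F\cdot E=\int\nabla g_F\cdot B\nabla g_E=\int F\cdot\nabla g_E .
$$
The lemma follows with $R=\nabla g_E$.
\end{proof}

\subsection{Proof of Theorem~\ref{Th.1}}\label{A.3}

The probability of $\Xi$ and the bound on $\tp-p$ were obtained in
Appendix~\ref{A.2}. Fix $k$ and $\alpha$, and put
$$
V^*=\nabla u+R,\qquad\zeta(F)=\cY'(F)-\int F\cdot V^*,\qquad
d_{\alpha'}=\|\hat V_{\alpha'}-V^*\|_{\tp}\,.
$$
Up to a term not depending on $\alpha'$, the criterion in \eqref{Ad.6} equals
$d_{\alpha'}^2-2\zeta(\tp\hat V_{\alpha'})$. Define, with the convention $0/0=0$,
$$
Z^2=\sum_{\alpha'\in\cA}
\frac{\zeta^2\big(\tp(\hat V_{\alpha'}-\hat V_\alpha)\big)}
{\|\hat V_{\alpha'}-\hat V_\alpha\|_{\tp}^2}\,.
$$
The validation block is independent of the training block. By Lemma~\ref{Le.lin} and
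the Poincar\'e inequality, each summand has expectation at most $CL^2/\nu$. Hence
$\E_kZ^2\le CL^6/\nu$. The definition of $\hat\alpha$ gives
$$
d_{\hat\alpha}^2-d_\alpha^2\le2Z\,\|\hat V_{\hat\alpha}-\hat V_\alpha\|_{\tp}
\le2Z\,(d_{\hat\alpha}+d_\alpha),
$$
so that $d_{\hat\alpha}\le d_\alpha+2Z$. On $\Xi$ the field $\nabla u$ belongs to the
closed convex set onto which we project in \eqref{Ad.6}. Therefore
$$
\|\nabla(\hat u_k-u)\|_{\tp}\le\|\hat V_{\hat\alpha}-\nabla u\|_{\tp}
\le\|\hat V_\alpha-\nabla u\|_{\tp}+2Z+2\|R\|_{\tp}\,.
$$
Minkowski's inequality and the bound on $R$ complete the proof. \qed

\subsection{Proof of \eqref{U.5}}\label{A.4}

Put $a^2=p*\varrho_{1/L}+C_1L^{-\eta}$, with $C_1$ so large that $a^2\ge p+\nu^{-c}$.
Then $a^2=p+o(1)$ and $\|\nabla^ia\|_\infty\le CL^i$ for $i\le2$. Consider the finite
rank operator
$$
\cB F=\big(\sqrt{\tp}\,\chi_l\,M_{\lambda_l}F\big)_l ,
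$$
with values in a direct sum of $L_2$ spaces. Its operator norm is at most $CL^{d/2}$.
Its squared Hilbert--Schmidt norm is
$d\sum_l\int\tp\chi_l^2\sum_\omega\lambda_l^2(\omega)\le C\Omega^d$.

Let $F_i$ be the images under $\cB^*$ of an orthonormal basis of the range of $\cB$.
They are trigonometric polynomials, and $\int F_i\cdot\xi=\cY(F_i)-\E_k\cY(F_i)$. By
\eqref{U.4}, Lemma~\ref{Le.lin} and Parseval's identity,
\begin{equation}\label{A.v1}
\nu_k\E_k\|\Lambda\xi\|_{\tp}^2\le\nu_k\E_k\|\cB\xi\|^2\le\sum_i\|a\,g_{F_i}\|^2
=\sum_\omega v_\omega,\qquad v_\omega=\sum_i\Big|\int a\,g_{F_i}e_\omega\Big|^2 .
\end{equation}
Let $h_\omega\in H^1$ have zero mean and satisfy
$\int B\nabla h_\omega\cdot\nabla h=\int a\,e_\omega h$ for all $h\in H^1$ with zero mean.
Then $\int a\,g_Fe_\omega=\int F\cdot\nabla h_\omega$, and so
$$
v_\omega=\|\cB\nabla h_\omega\|^2 .
$$
We split the sum in \eqref{A.v1} into three parts. Below we use the Poincar\'e
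inequality and the bound $|\int fe_\omega|\le\|\nabla f\|/|\omega|$.

\emph{High frequencies.} Since $\|\nabla(ag_F)\|\le CL\|F\|$,
$$
\sum_{|\omega|>L^2\Omega}v_\omega\le\frac1{L^4\Omega^2}\sum_i\|\nabla(a\,g_{F_i})\|^2
\le\frac C{L^2\Omega^2}\sum_i\|F_i\|^2\le\frac{C\,\Omega^D}{L^2}\,.
$$

\emph{Low frequencies.} For $h$ with zero mean we have
$|\int ae_\omega h|\le CL\|\nabla h\|/(1+|\omega|)$. Thus
$\|\nabla h_\omega\|\le CL/(1+|\omega|)$, and
$$
\sum_{|\omega|<\Omega^{3/4}}v_\omega\le CL^{d+2}\,\Omega^{3D/4}=o(\Omega^D).
$$

\emph{Intermediate frequencies.} Let $\Omega^{3/4}\le|\omega|\le L^2\Omega$, and let
$\bar B$ be $B$ mollified at scale $\Omega^{-1/4}$. Since $[B]_\eta\le C$, we have
$\|B-\bar B\|_\infty\le C\Omega^{-\eta/4}$ and
$\|\nabla^i\bar B\|_\infty\le C\Omega^{i/4}$ for $i\le2$. Put
$$
c_\omega=\frac a{\omega\cdot\bar B\omega},\qquad G_\omega=\ii\,\omega\,c_\omega e_\omega .
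$$
Then $\|\nabla^ic_\omega\|_\infty\le C\Omega^{i/4}|\omega|^{-2}$ for $i\le2$, and
$$
-\dv(\bar BG_\omega)=a\,e_\omega-\ii\,e_\omega\dv(c_\omega\bar B\omega),\qquad
\|\nabla(c_\omega e_\omega)-G_\omega\|\le C\Omega^{1/4}|\omega|^{-2}.
$$
For $h$ with zero mean,
$$
\Big|\int e_\omega\,h\,\dv(c_\omega\bar B\omega)\Big|
\le C\,\Omega^{1/2}|\omega|^{-2}\|\nabla h\|.
$$
Combining these bounds and using $|\omega|\ge\Omega^{3/4}$, we obtain
$$
\Big|\int B\nabla(c_\omega e_\omega-h_\omega)\cdot\nabla h\Big|
\le C\,\Omega^{-\eta/4}|\omega|^{-1}\|\nabla h\|.
$$
Take for $h$ the complex conjugate of $c_\omega e_\omega-h_\omega$, minus its mean.
Ellipticity gives
$$
\|\nabla h_\omega-G_\omega\|\le C\,\Omega^{-\eta/4}|\omega|^{-1}.
$$
Moreover $\Lip(\lambda_l)\le C/\Omega$, so by \eqref{A.m1}
$$
\|M_{\lambda_l}G_\omega-\lambda_l(\omega)G_\omega\|\le C\,\Omega^{-3/4}|\omega|^{-1}.
$$
Consequently
$$
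\sqrt{v_\omega}\le
\Big(\sum_l\lambda_l^2(\omega)\int\chi_l^2\,\tp\,|\omega|^2c_\omega^2\Big)^{1/2}
+CL^{d/2}\,\Omega^{-\eta/4}|\omega|^{-1}.
$$
The squares of the last terms sum to at most
$CL^d\Omega^{-\eta/2}(L^2\Omega)^D=o(\Omega^D)$.

For the main term we use Lemma~\ref{Le.pilot}. Uniformly in $x$ in the support of
$\chi_l$,
$$
\tp(x)\,c_\omega^2(x)=\frac{1+o(1)}{(\omega\cdot A_u^{-1}(x)\,\omega)^2}\,,\qquad
\Omega_l=(1+o(1))\,\Omega\,p(x)^{1/(2s)}.
$$
The functions $w_\beta$ are supported in $[0,2]$ and converge uniformly to
$(1-z^s)_+$. By Lemma~\ref{Le.sum} with $J=1$, the sum over $\omega$ of the squared main
terms is at most
$$
(1+o(1))\,c_s\,\Omega^D\sum_l\int\chi_l^2\,p^{D/(2s)}\,\Phi(A_u)
=(1+o(1))\,c_s\,\Omega^D\,\varsigma(p,u).
$$
Minkowski's inequality and \eqref{A.v1} now give \eqref{U.5}. \qed

\end{document}
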